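\documentclass[11pt,a4paper]{article}
\usepackage{amssymb,amsmath,amsthm,fullpage,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{The Tracy--Widom distributions in the complex plane:\\ tronqu\'ee sectors and Boutroux asymptotics for every $\beta>0$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Tracy--Widom distribution function $F_2$ is the tau function of a tronqu\'ee solution of the Painlev\'e II equation. We show that the complex-analytic structure behind this fact persists for every Dyson index $\beta>0$. The function $F_\beta$ is entire of order three, and its indicator is $\beta/2$ times that of $F_2$. It has only finitely many zeros in each closed subsector of $|\arg(\pm s)|<\pi/3$. In the two remaining sectors it is asymptotic to a theta function of modulus $\beta\tau/2$ with explicit characteristics, where $\tau$ is the modulus of the Boutroux curve. This gives Bohr--Sommerfeld rules for its zeros. The proof combines two linear equations, dual under $\beta\mapsto4/\beta$, each of which produces one period of the theta function.
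\end{abstract}

\tableofcontents

\section{Introduction and statement of results}

Fix $\beta>0$ and write
$$b=\beta/2 .$$
The Gaussian $\beta$-ensemble is the law on $\R^N$ with density proportional to $\prod_{i<j}|x_i-x_j|^\beta\prod_ie^{-\beta x_i^2/4}$. Ram\'irez, Rider and Vir\'ag \cite[Theorems 1.1 and 1.3]{RRV} proved that
\begin{equation}
F_{N,\beta}(s)=\mathbb P\bigl(N^{1/6}(\max_ix_i-2\sqrt N)\le s\bigr)
\end{equation}
converges weakly to a distribution function $F_\beta$, the Tracy--Widom law of index $\beta$, and that
\begin{equation}\label{eq:RRV}
\ln F_\beta(-r)\sim-\frac{\beta}{24}r^3,\qquad \ln(1-F_\beta(r))\sim-\frac{2\beta}{3}r^{3/2},\qquad r\to+\infty .
\end{equation}
The subject of this paper is $F_\beta$ as a function of a complex variable.

\subsection{Tronqu\'ee solutions and the Tracy--Widom laws}

For $\beta=2$ one has $(\ln F_2)''=-q^2$, where $q$ is the Hastings--McLeod solution of $q''=2q^3+sq$ \cite{TW}. The Hamiltonian $F_2'/F_2$ is the member $\alpha=\omega=0$ of the tronqu\'ee family whose total integrals were evaluated by Dai, Xu and Zhang \cite{DXZ}. Three facts about the complex plane express the Painlev\'e nature of $F_2$.
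\begin{itemize}
\item \emph{The Painlev\'e property.} The function $F_2$ is entire, and its zeros are the poles of $q$.
\item \emph{The tronqu\'ee property.} The zeros avoid two sectors of opening $2\pi/3$; see \cite[Chapter 11]{FIKN}. Huang, Xu and Zhang \cite{HXZ} proved that this holds all the way to the origin.
\item \emph{Boutroux asymptotics.} Elsewhere, Painlev\'e II transcendents are modulated elliptic functions \cite{Boutroux}. The phase shifts were found by Novokshenov and Kapaev; see \cite{IK,FIKN}.
\end{itemize}

How much of this structure survives for other $\beta$? The cases $\beta=1,4$ reduce to $q$ \cite{TW96}. Bloemendal and Vir\'ag \cite{BV} described every $F_\beta$ through a parabolic equation, which is a quantization of Painlev\'e II. For even $\beta$, work of Rumanov \cite{Rum6}, of Grava, Its, Kapaev and Mezzadri \cite{GIKM} and of Its and Prokhorov \cite{IP} led to the matrix Painlev\'e II representation proved by Wang and Xu \cite{WX}. For all $\beta$, Duan \cite{Duan} recently proved the full tail expansions on the real axis, including the left-tail constant predicted in \cite{BEMN}. For general $\beta$ we know of no result on the asymptotics of $F_\beta$ off the real axis, nor of a proof that it is entire.

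We prove versions of all three properties for every $\beta>0$.

\subsection{The Boutroux curve}\label{sec:curve}

Consider the open sectors
$$
\cS_R=\{|\arg s|<\tfrac\pi3\},\qquad \cS_L=-\cS_R,\qquad \cS_\pm=\{\tfrac\pi3<\pm\arg s<\tfrac{2\pi}3\}
$$
and the curves
\begin{equation}\label{eq:curve}
y^2=\zeta+s+\frac E\zeta .
\end{equation}
Nothing in this subsection depends on $\beta$, and its assertions are proved in Section \ref{sec:stokes}.

For $s\in\cS_\pm$ there is exactly one value $E=\cE(s)$ for which \eqref{eq:curve} has genus one and all periods of $y\,d\zeta$ are purely imaginary. We put $\cE(s)=0$ on $\overline{\cS_R}$ and $\cE(s)=s^2/4$ on $\overline{\cS_L}$. Then $\cE$ is continuous on $\C$ and positively homogeneous of degree two, and
\begin{equation}\label{eq:h}
h(s):=\tfrac13\Re\bigl(s\,\cE(s)\bigr)\qquad\text{satisfies}\qquad dh=\Re(\cE\,ds).
\end{equation}

Let $s\in\cS_+$ and $E=\cE(s)$. The zeros of $y$ can be labelled so that $0$ is joined to $\zeta_1$, and $\zeta_1$ to $\zeta_2$, by arcs along which $y\,d\zeta$ is purely imaginary. Let $\mathfrak a$ and $\mathfrak b$ be the cycles lying over these two arcs, oriented so that
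\begin{equation}
A(s)=\frac1{2\pi i}\oint_{\mathfrak a}y\,d\zeta>0,\qquad B(s)=\frac1{2\pi i}\oint_{\mathfrak b}y\,d\zeta>0 .
\end{equation}
The map $(A,B):\cS_+\to(0,\infty)^2$ is a diffeomorphism, homogeneous of degree $3/2$. Finally, set
\begin{equation}
\omega_A=\oint_{\mathfrak a}\frac{d\zeta}{2\zeta y},\quad \omega_B=\oint_{\mathfrak b}\frac{d\zeta}{2\zeta y},\quad
\eta_A=\oint_{\mathfrak a}\frac{d\zeta}{2y},\quad \eta_B=\oint_{\mathfrak b}\frac{d\zeta}{2y},\quad \tau=-\frac{\omega_B}{\omega_A}.
\end{equation}
These quantities satisfy
\begin{equation}\label{eq:legendre}
\Im\tau>0,\qquad \eta_A\omega_B-\eta_B\omega_A=2\pi i,\qquad ds=\omega_B\,dA-\omega_A\,dB .
\end{equation}

\subsection{Statement of results}

The first theorem gives the analytic continuation and the growth in every direction.

\begin{thm}\label{thm:entire}
For every $\beta>0$ there is a constant $K$ such that
\begin{equation}\label{eq:uniform}
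|F_{N,\beta}(s)|\le e^{K(1+|s|^3)},\qquad s\in\C,\quad N\ge1 .
\end{equation}
The function $F_\beta$ extends to an entire function of order three, and $F_{N,\beta}\to F_\beta$ locally uniformly on $\C$. Moreover,
\begin{equation}\label{eq:indicator}
R^{-3}\ln|F_\beta(Rz)|\to b\,h(z)\quad\text{in }L^1_{\rm loc}(\C),\qquad R\to\infty .
\end{equation}
The number of zeros of $F_\beta$ in $|s|\le R$ is asymptotic to $\frac{3b}{2\pi}R^3\int_0^{2\pi}h(e^{i\phi})\,d\phi$, and this integral is positive.
\end{thm}

The second theorem is the tronqu\'ee property. Fractional powers are principal.

\begin{thm}\label{thm:tronquee}
For every $\beta>0$, the function $F_\beta$ has finitely many zeros in each closed subsector of $\cS_L$ or $\cS_R$. As $s\to\infty$, uniformly in such subsectors,
\begin{align}
\frac{F_\beta'(s)}{F_\beta(s)}&=\frac\beta8s^2+\Bigl(1-\frac\beta2\Bigr)\sqrt{-\frac s2}+o(|s|^{1/2}), && s\in\cS_L,\label{eq:left}\\
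\ln|1-F_\beta(s)|&\le-\frac{2\beta}3\Re s^{3/2}+o(|s|^{3/2}), && s\in\cS_R.\label{eq:right}
\end{align}
\end{thm}

The third theorem concerns $\cS_+$; the sector $\cS_-$ follows by conjugation. We write
$$
\theta[p,q](X\,|\,\tau)=\sum_{k\in\Z}e^{\pi i\tau(k+p)^2+2\pi i(k+p)(X+q)},\qquad
B_*(s)=b\Bigl(B(s)+\frac12\Bigr)+\frac12 .
$$

\begin{thm}\label{thm:theta}
For every $\beta>0$ there is a function $C:\cS_+\to\C\setminus\{0\}$ such that, as $s\to\infty$ in any closed subsector of $\cS_+$,
\begin{equation}\label{eq:theta}
F_\beta(s+\delta)=C(s)\exp\Bigl(b\,\cE(s)\delta-\frac{b\eta_A}{2\omega_A}\delta^2\Bigr)
\Bigl(\theta[A(s),B_*(s)]\Bigl(-\frac{b\delta}{\omega_A}\,\Big|\,b\tau\Bigr)+o(1)\Bigr),
\end{equation}
uniformly for $|s|^{1/2}\delta$ in compact sets. Here $\omega_A,\eta_A,\tau$ are evaluated at $s$.
\end{thm}

The factor $C(s)$ drops out of logarithmic derivatives. Thus, wherever the theta function in the denominator stays away from zero, the analogue of the Hamiltonian has the explicit asymptotics
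\begin{equation}
\frac{F_\beta'(s)}{F_\beta(s)}=b\,\cE(s)-\frac b{\omega_A}\,\frac{\theta'[A(s),B_*(s)](0\,|\,b\tau)}{\theta[A(s),B_*(s)](0\,|\,b\tau)}+o(|s|^{1/2}).
\end{equation}

\begin{rem}
The only results on $F_\beta$ used in the proofs of these theorems are the weak convergence of $F_{N,\beta}$ and the right tail in \eqref{eq:RRV}. We make no claim about zeros of bounded modulus. Near the four rays separating the sectors we obtain only Theorem \ref{thm:entire}.
\end{rem}

\subsection{Applications}

By Theorem \ref{thm:entire}, the density of the rescaled largest eigenvalue converges locally uniformly, together with all its derivatives. We record two further consequences.

\subsubsection*{Bohr--Sommerfeld rules for the zeros}

\begin{cor}\label{cor:zeros}
For integers $j\ge0$ and $k>\beta/4$, define $s_{j,k}\in\cS_+$ by
\begin{equation}
A(s_{j,k})=j+\frac12,\qquad B(s_{j,k})=\frac{2k}\beta-\frac12 .
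\end{equation}
In any closed subsector of $\cS_+$, the large zeros of $F_\beta$ are simple and have the form $s_{j,k}+o(|s_{j,k}|^{-1/2})$. Each large $s_{j,k}$ in the subsector accounts for exactly one zero.
\end{cor}

In the coordinates $(A,B+\frac12)$, the zeros of $F_\beta$ are therefore asymptotic to the pole lattice of the Hastings--McLeod solution, stretched by $2/\beta$ in one direction.

\subsubsection*{The large gap expansion off the real axis}

Duan \cite[Theorem 1.1]{Duan} proved that, for every $\beta>0$, there is an asymptotic expansion to all orders
\begin{equation}\label{eq:duan}
\ln F_\beta(-r)\sim-\frac{\beta}{24}r^3+\frac{\sqrt2(b-1)}3r^{3/2}+\frac{b+b^{-1}-3}8\ln r+\chi_\beta+\sum_{j\ge1}d_j(\beta)r^{-3j/2}
\end{equation}
as $r\to+\infty$, where $\chi_\beta$ is the constant of \cite{BEMN}.

\begin{cor}\label{cor:gap}
The expansion \eqref{eq:duan} holds uniformly in closed subsectors of $|\arg r|<\pi/3$. In particular, it can be differentiated term by term any number of times.
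\end{cor}

\subsection{Method and organization of the paper}

The averages of the powers $1$ and $-b$ of the characteristic polynomial, restricted to the event that all particles lie below $s$, satisfy linear partial differential equations. These are the two known quantum Painlev\'e equations of the ensemble; see Nagoya \cite{Nagoya} and Rumanov \cite{Rum}. Both averages have $F_{N,\beta}(s)$ as their leading coefficient at infinity.

We rescale $F_\beta$ around a point where $\ln|F_\beta|$ is touched from above by a smooth function, which yields a normal family. This device is borrowed from Wiman--Valiron theory and from viscosity solutions. We then treat the two equations by the complex WKB method, regarding $\partial_s$ as an operator-valued coefficient. Each equation forces one quasi-period on the limit function, and the two together identify it.

Theta functions with modulus proportional to $\beta$ are familiar from real multi-cut ensembles \cite{BG}. For matrix models with complex potentials, theta functions on Boutroux curves appear in \cite{BDE,Eynard}. Complex one-cut ensembles with even $\beta$ were analysed rigorously in \cite{GKL}. We do not use these results.

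Section \ref{sec:stokes} describes the Stokes graphs of \eqref{eq:curve}. Section \ref{sec:wkb} contains the differential identities and the WKB estimates. The possible scaling limits are determined in Section \ref{sec:limits}, and the main results are proved in Section \ref{sec:proofs}.

\section{Stokes graphs of the curve}\label{sec:stokes}

In this section we write $z$ for $s$ in \eqref{eq:curve}. With $\zeta=\xi^2$ we have
$$
dS:=y\,d\zeta=2\sqrt{P(\xi)}\,d\xi,\qquad P(\xi)=\xi^4+z\xi^2+E .
$$
The \emph{Stokes graph} is the union of the level curves of $\Re S$ issuing from the zeros of $P$. We recall the standard facts \cite{Fedoryuk,Strebel}.
\begin{itemize}
\item The complement of the graph consists of six domains $D_j$, $j\in\Z/6$, mapped by $S$ onto vertical half-planes, and of finitely many domains mapped onto vertical strips. The domain $D_j$ contains the far part of every ray with $|\arg\xi-j\pi/3|<\pi/6$.
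\item A component of the graph containing $m$ zeros, counted with multiplicity, is a tree bordering $m+2$ domains.
\item Each strip lies between two components. With the strips as edges, the components form a tree.
\end{itemize}
The symmetry $\xi\mapsto-\xi$ sends $D_j$ to $D_{j+3}$. The rotation $(\xi,z,E)\mapsto(e^{\pi i/3}\xi,e^{2\pi i/3}z,e^{4\pi i/3}E)$ shifts the labels by one.

Call a piecewise $C^1$ path \emph{monotone} if it avoids $0$ and the zeros of $P$, and the derivative of $\Re S$ along it has a strict constant sign. Consider a chain of domains in which consecutive members share an edge and the intermediate members are strips crossed from one side to the other. Every such chain carries a monotone path, which can be prolonged to infinity inside a half-plane.

\subsection{Connected graphs}

The graph is connected if and only if $\Re\int dS=0$ along every path joining two zeros of $P$. For simple zeros this says that the periods of $y\,d\zeta$ are imaginary. The next lemma is classical (cf.\ \cite{FIKN,IK}); we include a short proof.

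\begin{lem}\label{lem:connected}
For each $z$ there is exactly one $E=E_c(z)$ with connected graph. The function $E_c$ is continuous, equals $z^2/4$ if $z^3\ge0$, and equals $0$ if $z^3\le0$. If $z^3\notin\R$, the zeros of $P$ are simple and $E_c$ is real analytic near $z$.
\end{lem}

\begin{proof}
Suppose the graph is connected, and normalize $\Re S$ to vanish at the zeros. Then $(\Re S)/\sqrt P$ is single valued, continuous and odd, and its $\bar\xi$-derivative is $\bar P/|P|$. Hence
$$
\iint_{|\xi|<r}\frac{\bar P}{|P|}=\frac1{2i}\oint_{|\xi|=r}\frac{\Re S}{\sqrt P}\,d\xi .
$$
At infinity, $\Re S=\Re(\frac23\xi^3+z\xi)+O(\xi^{-1})$ and $P^{-1/2}=\xi^{-2}-\frac z2\xi^{-4}+O(\xi^{-6})$. So the right side is independent of $E$ up to $O(r^{-2})$. If $E_0$ and $E_1$ both give connected graphs, it follows that
$$
\Re\Bigl[(E_1-E_0)\Bigl(\frac{\bar P_1}{|P_1|}-\frac{\bar P_0}{|P_0|}\Bigr)\Bigr]=(|P_0|+|P_1|)\Bigl(1-\cos\arg\frac{P_1}{P_0}\Bigr)\ge0
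$$
has integral zero over $\C$. Thus $E_0=E_1$.

A multiple zero occurs only in the cases
\begin{equation}\label{eq:degenerate}
E=0,\quad S=\tfrac23(\xi^2+z)^{3/2},\qquad\text{and}\qquad E=z^2/4,\quad S=\tfrac23\xi^3+z\xi .
\end{equation}
Here the graph is connected exactly when $z^3\le0$ and $z^3\ge0$, respectively. In particular $E_c(0)=0$.

Connectedness is a closed condition, invariant under $(z,E)\mapsto(rz,r^2E)$ for $r>0$. Together with uniqueness at $z=0$, this gives $|E_c(z)|\le C|z|^2$. So $E_c$ has a closed domain and is continuous. Off the six rays $z^3\in\R$, the domain is open and $E_c$ is real analytic by the implicit function theorem, because the periods of the holomorphic differential $\partial_Ey\,d\zeta$ are independent over $\R$.

It remains to see that the domain meets one of the six open sectors, since rotation and conjugation permute them transitively. Glue six half-planes along a centrally symmetric planar metric tree with four trivalent vertices and six infinite edges. This produces an even quartic differential with simple zeros and connected graph.
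\end{proof}

A monotone path crosses a connected graph at most once. So two half-planes share an edge if and only if a monotone path joins them, which is an open condition. The pairs that share an edge are therefore constant on each open sector, and they include those of its two boundary rays.

By \eqref{eq:degenerate}, for $z>0$ the pair $(D_0,D_3)$ shares a finite edge, and for $z<0$ so do $(D_1,D_5)$ and $(D_2,D_4)$. Rotating these two pictures to $\arg z=2\pi/3$ and $\arg z=\pi/3$, we find that for $z\in\cS_+$ the three finite edges are
\begin{equation}\label{eq:edges}
[-\xi_1,\xi_1]\ \text{between }D_1,D_4;\qquad [\xi_1,\xi_2]\ \text{between }D_0,D_4;\qquad [-\xi_1,-\xi_2]\ \text{between }D_1,D_3 .
\end{equation}
The first passes through $0$. With $\zeta_j=\xi_j^2$, their lengths in the metric $|dS|$ are $2\pi A$, $\pi B$ and $\pi B$.

We can now verify Section \ref{sec:curve}, with $\cE=E_c$ on $\cS_\pm$. We have
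$$2\pi i\,dA=\eta_A\,dz+\omega_A\,dE,\qquad 2\pi i\,dB=\eta_B\,dz+\omega_B\,dE.$$
Legendre's relation reads $\eta_A\omega_B-\eta_B\omega_A=\pm2\pi i$, with the sign of $\Im\tau$. Hence $\pm dz=\omega_B\,dA-\omega_A\,dB$, and the homogeneous map $z\mapsto(B,A)$ is a local diffeomorphism whose orientation is the sign of $\Im\tau$. The central edge collapses as $\arg z\to\pi/3$, and the other two collapse as $\arg z\to2\pi/3$. So $A/B$ runs from $0$ to $\infty$, and the map is bijective and orientation preserving. This proves \eqref{eq:legendre}. Finally, $dE\wedge dz=-2\pi i\,dA\wedge dB$ is imaginary, so $\Re(\cE\,dz)$ is closed, and homogeneity gives \eqref{eq:h}.

\subsection{Graphs without links}

A \emph{link of the first kind} is a monotone path from infinity in $D_0$ to infinity in $D_3$. A \emph{link of the second kind} is a monotone path from infinity in $D_1$ to infinity in $D_{-1}$ that separates $0$ from the far part of the positive axis.

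\begin{lem}\label{lem:links}
If there is no link of either kind, then $E=\cE(z)$. For $z\in\cS_L$ and $E=z^2/4$, there is one strip $\Sigma$, it contains $0$, and the domains around the double zero $\xi_0=\sqrt{-z/2}$ are $D_{-1},D_0,D_1,\Sigma$.
\end{lem}

\begin{proof}
By central symmetry, the numbers of zeros in the components are $(4)$, $(1,1,1,1)$, $(2,2)$ or $(1,2,1)$.

\emph{Case $(4)$.} Here $E=E_c(z)$. As shown above, for $z\in\cS_R$ the domains $D_0,D_3$ share an edge. For $z\in\cS_L$ the domains $D_1,D_{-1}$ share an edge lying between $0$ and $D_0$. Either edge gives a link. Hence $z\in\overline{\cS_+\cup\cS_-}$ and $E=\cE(z)$.

\emph{Case $(1,1,1,1)$.} At each component, any two of the three domains share an edge. So any two half-planes are joined by a monotone path, and there is a link.

\emph{Case $(2,2)$.} There is one strip $\Sigma\ni0$, and one component borders $D_{j-1},D_j,D_{j+1},\Sigma$ for some $j\in\{-1,0,1\}$. If $D_0$ shares an edge with $\Sigma$, then so does $D_3$ on the opposite side, and there is a link. Thus $j=0$, and a finite edge could only lie between $D_1$ and $D_{-1}$. That would give a link of the second kind. So the zeros are double and $E=z^2/4$.

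By \eqref{eq:degenerate}, the graph for $E=z^2/4$ is disconnected on three open sectors. The label $j$ is constant on each, is shifted by the rotation, and equals $0$ for $z<0$. Hence $j=0$ exactly when $z\in\cS_L$. This also proves the last assertion.

\emph{Case $(1,2,1)$.} The middle component contains $0$ and borders $D_j,\Sigma,D_{j+3},-\Sigma$, where $j\in\{-1,0,1\}$ and the strip $\Sigma$ leads to $D_{j+1}$ and $D_{j+2}$. If $j=1$, the chain $D_1,-\Sigma,D_{-1}$ gives a link of the second kind; $j=-1$ is symmetric.

If $j=0$, a finite edge would lie either between $D_0$ and $D_3$ or between $\Sigma$ and $-\Sigma$. Both give a link, since the edge can be crossed on either side of $0$. So $0$ is a double zero and $E=0$. As in the previous case, $j=0$ exactly when $z\in\cS_R$.
\end{proof}

\section{Differential identities and WKB estimates}\label{sec:wkb}

For a holomorphic function of $t$ let $\|f\|_\rho=\sup_{|t|\le\rho}|f(t)|$. We use Ovsyannikov's estimate from the Cauchy--Kovalevskaya theory. Suppose that operators $\cK_j$ satisfy $\|\cK_jf\|_r\le(M+C_1/\delta)\|f\|_{r+\delta}$ whenever $r+\delta\le\rho+d$. Taking $\delta=d/m$ gives
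\begin{equation}\label{eq:ovs}
\|\cK_1\cdots\cK_mf\|_\rho\le e^{Md/C_1}(C_1m/d)^m\|f\|_{\rho+d}.
\end{equation}
For a Volterra equation on a path of length $L$, the $m$-th iterate carries a further factor $L^m/m!$. The Picard series therefore converges for $d=2eC_1L$, whatever the value of $M$.

\subsection{Two dual equations}

The particles $\lambda_i=N^{1/6}(x_i-2\sqrt N)$ have a density $\varrho_N$ proportional to $\prod_{i<j}|\lambda_i-\lambda_j|^{2b}\prod_ie^{-bV(\lambda_i)}$, where
$$V(\lambda)=2N^{1/3}\lambda+\tfrac12N^{-1/3}\lambda^2 .$$
Let $\nu\in\{1,-b\}$, so that
\begin{equation}\label{eq:nu}
\nu^2+(b-1)\nu-b=0 .
\end{equation}
For real $\lambda>s$ define
$$
\Phi_\nu(s,\lambda)=\int_{(-\infty,s)^N}\prod_i(\lambda-\lambda_i)^\nu\,\varrho_N,\qquad \Psi_\nu=e^{-\nu V(\lambda)/2}\Phi_\nu .
$$

\begin{lem}\label{lem:pde}
The function $F_{N,\beta}$ is entire, with
\begin{equation}\label{eq:trivial}
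\ln|F_{N,\beta}(s)|\le\tfrac b2N^{2/3}(\Im s)^2 .
\end{equation}
The function $\Psi_1$ is entire in $(s,\lambda)$. The function $\Psi_{-b}$ is holomorphic for $s\in\C$ and $\lambda-s$ in the universal cover of $\C\setminus\{0\}$. Both satisfy
\begin{equation}\label{eq:pde}
\nu^{-2}\partial_\lambda^2\Psi_\nu=\Bigl(\lambda+\frac{\lambda^2}{4N^{2/3}}-\frac1{2\nu N^{1/3}}\Bigr)\Psi_\nu+\frac{\partial_s\Psi_\nu}{b(\lambda-s)} .
\end{equation}
Locally uniformly in $s$,
\begin{equation}\label{eq:infinity}
\Phi_\nu(s,\lambda)=\lambda^{\nu N}\bigl(F_{N,\beta}(s)+O(1/\lambda)\bigr),\qquad\lambda\to\infty,\quad|\arg(\lambda-s)|\le\tfrac{3\pi}4 .
\end{equation}
For $\nu=1$, \eqref{eq:pde} and \eqref{eq:infinity} also hold with $F_{N,\beta}$ and $\Phi_1$ replaced by $1-F_{N,\beta}$ and $\Phi_1(+\infty,\lambda)-\Phi_1(s,\lambda)$.
\end{lem}

\begin{proof}
Use $s-\lambda_i>0$ as integration variables. This gives \eqref{eq:trivial}, \eqref{eq:infinity} and analyticity, at first with $\lambda-s\notin(-\infty,0]$ if $\nu=-b$.

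Let $I$ be the integrand of $\Phi_\nu$, and let $G_j=\sum_i(\lambda-\lambda_i)^{-j}$. Then
$$
\sum_i\partial_{\lambda_i}\frac I{\lambda-\lambda_i}=\bigl(bG_1^2+(1-\nu-b)G_2-bV'(\lambda)G_1+bN^{2/3}\bigr)I .
$$
We have $\partial_\lambda I=\nu G_1I$ and $\partial_\lambda^2I=(\nu^2G_1^2-\nu G_2)I$. By \eqref{eq:nu}, the right side equals $b(\nu^{-2}\partial_\lambda^2-\nu^{-1}V'\partial_\lambda+N^{2/3})I$. Since $I$ is absolutely continuous in each variable, the left side integrates to $\partial_s\Phi_\nu/(\lambda-s)$. Conjugating by $e^{\nu V/2}$ gives \eqref{eq:pde}. The same computation over $\R^N$ has no boundary term, which gives the last assertion.

In the variables $(s,\lambda-s)$, equation \eqref{eq:pde} is an evolution equation in $\lambda-s\ne0$. It is of first order in $\partial_s$, and the coefficient of $\partial_s$ does not depend on $s$. By \eqref{eq:ovs}, Picard iteration continues Cauchy data entire in $s$ along every path in $\C\setminus\{0\}$.
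\end{proof}

\subsection{Rescaling}

A \emph{scaling sequence} consists of integers $N_n$, numbers $R_n\to\infty$ and $C_n\neq0$, and points $(z_n,E_n)\to(z,E)$, such that
$$\varepsilon_n:=\tfrac14R_nN_n^{-2/3}\to0 .$$
We put $\hbar=R_n^{-3/2}$ and $s_n=R_nz_n$. We take $f_n=F_{N_n,\beta}$, except in Proposition \ref{pro:right}, where $f_n=1-F_{N_n,\beta}$ and $\nu=1$. Define
\begin{align}
g_n(t)&=C_n^{-1}e^{-bE_nt/\hbar}f_n(s_n+R_n^{-1/2}t),\label{eq:gn}\\
\psi(t,\zeta)&=C_n^{-1}e^{-bE_nt/\hbar}\Psi_\nu(s_n+R_n^{-1/2}t,\;s_n+R_n\zeta).\nonumber
\end{align}
The sequence is called \emph{regular} if $\varepsilon_n=o(\hbar)$ and $g_n\to g\not\equiv0$ locally uniformly on $\C$.

With $k=\nu/\hbar$ and primes denoting $\partial_\zeta$, equation \eqref{eq:pde} becomes
\begin{equation}\label{eq:scaled}
\psi''=k^2(y_n^2+\hbar\cL_n)\psi,
\end{equation}
where
$$
y_n^2=\zeta+z_n+\frac{E_n}\zeta+\varepsilon_n(\zeta+z_n)^2-\frac{\hbar\sqrt{\varepsilon_n}}\nu,\qquad
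\cL_n=\frac1{\zeta-\hbar t}\Bigl(\frac{\partial_t}b+\frac{E_nt}\zeta\Bigr).
$$
In $U=\{|\zeta|\ge r_0,\ |\arg\zeta|\le2\pi/3\}$, with $r_0$ large, we have $y_n^2=\zeta(1+\varepsilon_n\zeta)(1+O(1/\zeta))$ uniformly in $n$. We take the product of the principal roots of the three factors as $y_n$, and set
$$W=y_n^{-1/2}e^{-kS_n},\qquad S_n'=y_n .$$
For fixed $n$ and $\lambda=s_n+R_n\zeta\to\infty$, we have $R_n^{1/2}y_n=\frac12V'(\lambda)-(N_n+\frac1{2\nu})\lambda^{-1}+O(\lambda^{-2})$. So the constant in $S_n$ can be fixed by requiring
\begin{equation}\label{eq:W}
W\sim e^{-\nu V(\lambda)/2}\lambda^{\nu N_n},\qquad\zeta\to\infty\text{ in }U .
\end{equation}
Note that one normalization serves all of $U$.

Write $\psi=W(\alpha_++\alpha_-)$ and $\psi'+\frac{y_n'}{2y_n}\psi=-ky_nW(\alpha_+-\alpha_-)$, and put $\varphi=\alpha_++\alpha_-=\psi/W$. Then \eqref{eq:scaled} is equivalent to
\begin{equation}\label{eq:system}
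\alpha_+'=-\cK\varphi,\qquad\alpha_-'=2ky_n\alpha_-+\cK\varphi,\qquad
\cK=\frac{\nu\cL_n}{2y_n}-\frac{(y_n^{-1/2})''}{2k\,y_n^{1/2}} .
\end{equation}
Changing the sign of $y_n$ interchanges $W\alpha_+$ and $W\alpha_-$.

\subsection{Estimates along monotone paths}

An \emph{admissible path} is the projection to the $\zeta$-plane of a path that is monotone for the limit $(z,E)$, oriented so that $\Re(\nu y\,d\zeta)<0$. An infinite end must follow the positive axis if $\nu=1$, and the imaginary axis if $\nu=-b$. If the path starts at infinity, then $y_n$, $W$ and $\psi$ are continued along it from $U$. In that case \eqref{eq:infinity} and \eqref{eq:W} give the initial values
\begin{equation}\label{eq:initial}
\alpha_+=g_n,\qquad\alpha_-=0 .
\end{equation}
We parametrize the path by $x\in[0,L]$, with $dx=(1+|\zeta|)^{-3/2}|d\zeta|$. Thus $L<\infty$.

\begin{lem}\label{lem:wkb}
For a scaling sequence and an admissible path there are $C_0,c>0$ with the following property. For all $\rho\geq0$ and $d\ge2C_0$ there is $C$ such that, for large $n$:
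\begin{enumerate}
\item[(a)] If the path starts at infinity, then $\|\varphi(x)-g_n\|_\rho\le Cx\|g_n\|_{\rho+d}$.
\item[(b)] With $\Lambda(x)=e^{2k(S_n(x)-S_n(0))}$,
$$
\|\varphi(x)\|_\rho\le C\Bigl(\|\alpha_+(L)\|_{\rho+d}+|\Lambda(x)|\,\|\alpha_-(0)\|_{\rho+d}+(C_0/d)^{c/\hbar}\sup_{x'}\|\varphi(x')\|_{\rho+d}\Bigr).
$$
The middle term is absent if the path starts at infinity.
\end{enumerate}
The constants are uniform under small $C^1$ perturbations of a compact part of the path.
\end{lem}

\begin{proof}
On the rays, $|y_n|\ge c|\zeta|^{1/2}$ and $y_n^{1/2}(y_n^{-1/2})''=O(\zeta^{-2})$ uniformly in $n$. By Cauchy's inequality, $\cK\,d\zeta/dx$ satisfies the hypothesis of \eqref{eq:ovs} for large $n$. Here $C_1$ is independent of $\rho,d,n$, and $M$ is independent of $n$.

On the rays $\pm i\R_+$, the number $\pm\arg y_n$ lies in $[\pi/4,\pi/2]$ modulo $\pi$, up to $O(1/r_0)$. On compact parts of the path, $y_n\to y$. Hence, for some $c>0$,
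\begin{equation}\label{eq:damping}
|e^{2k(S_n(x)-S_n(x'))}|\le e^{-2c(x-x')/\hbar},\qquad x'\le x .
\end{equation}
For (a), integrate both equations \eqref{eq:system} from \eqref{eq:initial}. This gives a Volterra equation for $\varphi$ with free term $g_n$ and scalar kernel bounded by $2$, and we sum its Picard series.

For (b), integrate the first equation from $L$ and the second from $0$:
$$
\varphi=\alpha_+(L)+\Lambda\,\alpha_-(0)+\cT\varphi,\qquad
\cT\varphi(x)=\int_x^L\cK\varphi\,d\zeta+\int_0^xe^{2k(S_n(x)-S_n(x'))}\cK\varphi\,d\zeta .
$$
Let $T$ be the positive operator on $[0,L]$ obtained by replacing $\cK\,d\zeta$ with $dx'$ and the kernel with its modulus. By \eqref{eq:damping}, $Te^{-mx}\le\frac2me^{-mx}$ for $1\le m\le c/\hbar$. Therefore $T^m1\le e^{mL}(2/m)^m$. Conjugating $T$ by $|\Lambda|$ interchanges the roles of $x'<x$ and $x'>x$, so also $T^m|\Lambda|\le e^{mL}(2/m)^m|\Lambda|$.

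By \eqref{eq:ovs}, the $m$-th iterate of $\cT$ thus contributes a factor $C(2e^LC_1/d)^m$. Iterating the equation $\lfloor c/\hbar\rfloor$ times gives (b).
\end{proof}

On the limit curve define, by integration from $\zeta=\infty$ along the path,
\begin{equation}\label{eq:uvw}
du=-\frac{d\zeta}{2\zeta y},\qquad dv=\frac E\zeta\,du,\qquad dw=v\,du .
\end{equation}

\begin{lem}\label{lem:transport}
For a regular sequence and an admissible path starting at infinity,
\begin{equation}\label{eq:a}
\psi/W\to a(t,\zeta):=g\Bigl(t+\frac\nu bu\Bigr)\exp\Bigl(\nu vt+\frac{\nu^2}bw\Bigr),
\end{equation}
locally uniformly for $t\in\C$ and $\zeta$ in a neighbourhood of the path.
\end{lem}

\begin{proof}
By Lemma \ref{lem:wkb}(a), the holomorphic functions $\varphi$ are locally bounded there, and every subsequential limit $a$ tends to $g$ at the initial end. Substituting $\psi=W\varphi$ in \eqref{eq:scaled} and using Cauchy's inequalities gives $-2y_n\varphi'=\nu\cL_n\varphi+O(\hbar)$. Hence $a'=\nu(u'\partial_t/b+v't)a$. Integration along the characteristics gives \eqref{eq:a}.
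\end{proof}

\section{Scaling limits for large $s$}\label{sec:limits}

\subsection{The leading order}

\begin{pro}\label{pro:leading}
Suppose that a scaling sequence satisfies $g_n(0)\to1$ and $\ln\|g_n\|_\rho=o(1/\hbar)$ for every $\rho$. Then $E=\cE(z)$.
\end{pro}

\begin{proof}
Otherwise Lemma \ref{lem:links} provides a link. Take $\nu=1$ if it is of the first kind and $\nu=-b$ if it is of the second kind. We obtain an admissible path with both ends at infinity.

At the final end, $\psi$ is again the function described by \eqref{eq:infinity}. For $\nu=1$ this holds because $\psi$ is single valued. For $\nu=-b$ it holds because the link can be deformed into $U$ without crossing $0$. Monotonicity forces $y_n$ to arrive with the opposite sign. So $\psi$ decays while $W$ grows, and $\alpha_+(L)=0$.

Parts (b) and (a) of Lemma \ref{lem:wkb} now give $|g_n(0)|\le C(C_0/d)^{c/\hbar}e^{o(1/\hbar)}\to0$, a contradiction.
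\end{proof}

\subsection{The elliptic sector}

\begin{pro}\label{pro:elliptic}
For a regular sequence with $z\in\cS_+$ and $E=\cE(z)$, we have $E_n-\cE(z_n)=O(\hbar)$. If $E_n=\cE(z_n)$, then the limits $\mu_A=\lim e^{2\pi iA(s_n)}$ and $\mu_B=\lim e^{2\pi iB_*(s_n)}$ exist, and
\begin{equation}\label{eq:periods}
g(t)=\mu_Ae^{\eta_A(t+\omega_A/(2b))}g(t+\omega_A/b),\qquad g(t)=\mu_Be^{b\eta_B(t+\omega_B/2)}g(t+\omega_B).
\end{equation}
The periods in \eqref{eq:periods} are evaluated at $z$.
\end{pro}

\begin{proof}
Suppose that two admissible paths $\Gamma_1,\Gamma_2$ from infinity end at the same point of the curve, with the same branch of $\psi$. Let $\mathfrak c$ be the loop on the curve, based at $\infty$, that follows $\Gamma_1$ and returns along $\Gamma_2$. Put
$$
\Pi_n=\oint_{\mathfrak c}y_n\,d\zeta,\qquad\omega=\oint_{\mathfrak c}\frac{d\zeta}{2\zeta y},\qquad\eta=\oint_{\mathfrak c}\frac{d\zeta}{2y},
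$$
where for $\Pi_n$ the loop is closed at finite distance inside $U$. Since $2y\,dy=(1-E/\zeta^2)d\zeta$, the increments of $u$ and $v$ along $\mathfrak c$ are $-\omega$ and $-\eta$. Let $w_0$ be the increment of $w$, and let $\sigma=\pm1$ be the factor acquired by $y^{-1/2}$.

If $(u,v,w)$ are the values at the end of $\Gamma_2$, those at the end of $\Gamma_1$ are $(u-\omega,v-\eta,w-\eta u+w_0)$. We compare the two expressions for $\psi$ given by Lemma \ref{lem:transport}. As $g\not\equiv0$, the sequence $e^{-\nu\Pi_n/\hbar}$ has a limit $\mu\in\C\setminus\{0\}$, and
\begin{equation}\label{eq:monodromy}
g(t)=\sigma\mu\exp\Bigl(-\nu\eta t+\frac{\nu^2}bw_0\Bigr)g\Bigl(t-\frac\nu b\omega\Bigr).
\end{equation}
We apply this twice, using \eqref{eq:edges} and a point $\xi_*\in D_1$.

\emph{The exponent $\nu=1$.} One path goes from $D_0$ to $\xi_*$ across the infinite edge between $D_0$ and $D_1$. The other goes from $D_0$ to $-\xi_*\in D_4$ across $[\xi_1,\xi_2]$. Remove from the $\zeta$-plane the arc $[0,\zeta_1]$ and the projection $[\zeta_2,\infty)$ of the edge between $D_4$ and $D_5$. The loop $\mathfrak c$ winds once around the resulting annulus, on which $y^{-1/2}$ is single valued. So $\sigma=1$, and we can number the paths so that $\mathfrak c=-\mathfrak a$.

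To compute $w_0$, deform $\mathfrak c$ to run along $[\zeta_2,\infty)$ and back. On this loop $v(-\omega-u)=-\eta-v(u)$, whence $w_0=\int_0^{-\omega}v\,du=\eta\omega/2$.

\emph{The exponent $\nu=-b$.} Let $\Gamma_1$ go from $D_1$ to $-\xi_*\in D_4$ across the central edge, between $0$ and $\xi_1$. Let $\Gamma_2$ go from $D_{-1}=D_5$ to $-\xi_*$ across the infinite edge. Both turn clockwise about $0$ and end on the same sheet of the universal cover of $\C\setminus\{0\}$.

The loop $\mathfrak c$ is homotopic to the following one: go from $\infty$ towards $0$ through $D_1$, make a small clockwise half-turn in the local parameter $\xi$, and return on the other sheet of the curve. In particular $\mathfrak c=\pm\mathfrak b$ in homology.

The half-turn multiplies $y^{-1/2}\sim{\rm const}\cdot\xi^{1/2}$ by $-i$. The large clockwise half-turn from $D_1$ to $D_4$, which corresponds to $\Gamma_2$, multiplies $y^{-1/2}\sim\xi^{-1/2}$ by $i$. Hence $\sigma=-1$.

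If $u_0$ is the value of $u$ at $\zeta=0$, then $v=-(u-u_0)^{-1}+O(1)$. The same symmetry as before, together with the half residue, gives $w_0=\eta\omega/2+\pi i$.

To fix the orientation, take the branch of $S$ off the finite edges that is odd near $\xi=\infty$. Let $ip$ be its limit at $0$ from $D_1$. Follow $\partial D_1$ from $0$ to $\xi_1$, then $\partial D_0$ to $\xi_2$, and then $\partial D_4$ back to $0$. The changes of $\Im S$ are $\pi A$, $-\pi B$ and $-\pi(A+B)$, and the final value is $-p$ by oddness. Thus $\oint_{\mathfrak c}dS=2ip=2\pi iB$, so that $\mathfrak c=\mathfrak b$.

Since $\varepsilon_n=o(\hbar)$, each $\Pi_n$ differs by $o(\hbar)$ from the corresponding period of \eqref{eq:curve} at $(z_n,E_n)$. The existence of the two limits $\mu$ shows that both periods have real part $O(\hbar)$. As $\omega_A,\omega_B$ are independent over $\R$, this gives $E_n-\cE(z_n)=O(\hbar)$.

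If $E_n=\cE(z_n)$, then $\Pi_n/\hbar$ equals $-2\pi iA(s_n)+o(1)$ in the first case and $2\pi iB(s_n)+o(1)$ in the second. Now \eqref{eq:monodromy} becomes \eqref{eq:periods}.
\end{proof}

\subsection{The tronqu\'ee sectors}

In these sectors we count zeros of $\psi$. Let $\ell$ be a positively oriented circle inside which $\psi$ is holomorphic, and suppose that \eqref{eq:a} holds uniformly along $\ell$ cut open at one point. For almost every $t$, the function $a(t,\cdot)$ has no zero on $\ell$. For such $t$ the argument principle gives integers $m_n\ge0$ with
\begin{equation}\label{eq:count}
2\pi i\,m_n=-\frac\nu\hbar\oint_\ell y_n\,d\zeta-\frac12\Delta_\ell\ln y+\Delta_\ell\ln a(t,\cdot)+o(1),
\end{equation}
where $\Delta_\ell$ denotes the increment along $\ell$.

\begin{pro}\label{pro:left}
For a regular sequence with $z\in\cS_L$ and $E=z^2/4$, we have $E_n-z_n^2/4=O(\hbar)$. If $E_n=z_n^2/4$ and $g$ has finite order, then
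\begin{equation}\label{eq:gleft}
g(t)=g(0)\exp\bigl((1-b)\xi_0t-\tfrac b2\xi_0^2t^2\bigr),\qquad\xi_0=\sqrt{-z/2}.
\end{equation}
\end{pro}

\begin{proof}
We work in the $\xi$-plane, where $y=(\xi^2-\xi_0^2)/\xi$ and $S=\frac23\xi^3+z\xi$. Let $\ell$ be a small circle $|(\xi-\xi_0)/(\xi+\xi_0)|={\rm const}$, cut open at a point of the strip $\Sigma$ of Lemma \ref{lem:links}. Continue $W$ and $a$ from $U$ through $D_{-1},D_0,D_1$, and then into $\Sigma$ from either side. We claim that \eqref{eq:a} holds along $\ell$ for both exponents.

For $\nu=-b$, admissible paths from infinity in $D_{\pm1}$ reach all of $\ell$, and Lemma \ref{lem:transport} applies. For $\nu=1$, paths from infinity in $D_0$ reach $D_{\pm1}$ but not $\Sigma$, and we use Lemma \ref{lem:wkb}(b).

Take $\xi_*\in D_1$ and an admissible path from $-\xi_*$ to $\xi_*$ that crosses $\Sigma$. By Lemma \ref{lem:transport}, $\alpha_\pm(L)$ are locally bounded in $t$. Solve \eqref{eq:system} backwards from $L$, using \eqref{eq:ovs} with $M=O(1/\hbar)$. This gives $\sup_x\|\varphi(x)\|_\rho\le e^{C'/\hbar}$ for large $n$, with $C'$ independent of $\rho$. So the last term in (b) tends to zero if $d$ is large.

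The two ends lie over the same $\zeta$ with opposite values of $y_n$, and $\psi$ is single valued. Therefore $W(0)\alpha_-(0)=W(L)\alpha_+(L)$, and the middle term in (b) equals
$$\bigl|e^{(2S_n(x)-S_n(0)-S_n(L))/\hbar}\bigr|\,\|\alpha_+(L)\|_{\rho+d}.$$
This is bounded where $\Re S<0$, and in particular near $\xi_0$, because $S(\xi_0)=-\frac43\xi_0^3$.

Varying the path, we see that $\varphi$ is locally bounded on $\Sigma\cap\{\Re S<0\}$ and across the edge between $\Sigma$ and $D_1$. By Vitali's theorem, \eqref{eq:a} extends there from $D_1$. The same argument applies to $D_{-1}$, and the claim follows.

Let $\omega=\oint_\ell d\zeta/(2\zeta y)=\pi i/\xi_0$. For both exponents,
$$\oint_\ell y_n\,d\zeta=\Pi_n+o(\hbar),\qquad \Pi_n:=\oint_\ell\sqrt{\zeta+z_n+E_n/\zeta}\,d\zeta=(\omega+o(1))(E_n-z_n^2/4).$$
By \eqref{eq:count}, $-\nu\Pi_n/(2\pi i\hbar)$ stays within bounded distance of $[0,\infty)$. The two values of $\nu$ have opposite signs, so $\Pi_n=O(\hbar)$. This is the first assertion.

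Now let $E_n=z_n^2/4$, so that $\Pi_n=0$. From \eqref{eq:uvw},
$$
u=\frac1{2\xi_0}\ln\frac{\xi+\xi_0}{\xi-\xi_0},\qquad v=\xi_0^2u-\frac{\xi_0^2}\xi,\qquad w=\frac{\xi_0^2u^2}2+\frac12\ln\Bigl(1-\frac{\xi_0^2}{\xi^2}\Bigr).
$$
Write $g(t)=H(t)\exp((1-b)\xi_0t-\frac b2\xi_0^2t^2)$. Up to a factor holomorphic and nonzero inside $\ell$,
$$a=H(t+\nu u/b)\,e^{(1-b)\xi_0\nu u/b}(\xi-\xi_0)^{\nu^2/(2b)} .$$
Along $\ell$, the function $u$ describes a straight segment with increment $-\omega$. The explicit terms in \eqref{eq:count} add up to $\pi i(\nu^2+(b-1)\nu-b)/b$, which vanishes by \eqref{eq:nu}.

Consequently, on each line parallel to $\omega$ and free of zeros of $H$, there are integers $m,m'\ge0$ with
$$\ln H(t+\omega)-\ln H(t)=2\pi im,\qquad\ln H(t-\omega/b)-\ln H(t)=2\pi im' .$$
Comparing the mean growth of $\arg H$ along the line gives $m=-bm'$, so $m=m'=0$. Thus $H$ is $\omega$-periodic, and by the argument principle it has no zeros between any two such lines. Being of finite order, $H$ is the exponential of a periodic polynomial, and hence is constant.
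\end{proof}

\begin{pro}\label{pro:right}
Consider a regular sequence with $f_n=1-F_{N_n,\beta}$, $z\in\cS_R$ and $E=0$. Then there are integers $m_n\ge0$ such that
\begin{equation}\label{eq:countright}
(1+o(1))\frac{E_n}{\hbar\sqrt z}=-2m_n+O(1).
\end{equation}
If $E_n=0$, then $g$ has the period $\pi i/(b\sqrt z)$.
\end{pro}

\begin{proof}
Take $\nu=1$. The function $S=\frac23(\zeta+z)^{3/2}$ maps the sector $\cS_R-z$, which contains $0$, onto a half-plane. Admissible paths passing on either side of $0$ therefore cover a small circle $\ell$ about $\zeta=0$, cut open at one point.

We have $\oint_\ell y_n\,d\zeta=\pi iE_nz^{-1/2}(1+o(1))$ and $\Delta_\ell\ln y=0$. Also $a=g(t+u/b)$ and $\Delta_\ell u=-\pi i/\sqrt z$. Both assertions follow from \eqref{eq:count}.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

\subsection{Proof of Theorem \ref{thm:entire}}

\emph{The uniform bound.} By \eqref{eq:trivial}, $K_N=\sup_s\ln|F_{N,\beta}(s)|/(1+|s|^3)$ is finite, and it is attained if it is positive. Suppose that $\kappa_n:=K_{N_n}\to\infty$, and let $s_n$ be a maximizer.

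We have $\ln|F_{N_n,\beta}|\le2\kappa_n$ on the unit disc and $\ln|F_{N_n,\beta}|\le0$ on $\R$, whereas $\ln|F_{N_n,\beta}(s_n)|\ge\kappa_n$. The two-constants theorem in the half-discs gives $|s_n|\ge c>0$. By \eqref{eq:trivial}, $\kappa_n|s_n|\le\frac b2N_n^{2/3}$. Set
$$R_n=\sqrt{\kappa_n}\,|s_n|,\qquad bR_n^2E_n=3\kappa_n|s_n|\bar s_n,\qquad C_n=F_{N_n,\beta}(s_n).$$
Then $R_n\to\infty$, $\varepsilon_n\to0$, $z_n\to0$ and $|E_n|=3/b$. Expanding $\kappa_n|s|^3$ at $s_n$ gives
$$\ln\|g_n\|_\rho=O(\kappa_n|s_n|/R_n)=O(R_n)=o(1/\hbar).$$
Along a subsequence, this contradicts Proposition \ref{pro:leading}, because $\cE(0)=0$. This proves \eqref{eq:uniform}.

By Vitali's theorem, $F_{N,\beta}$ converges locally uniformly to an entire extension of $F_\beta$. Being analytic and nondecreasing, $F_\beta$ is positive on $\R$.

From now on we may apply Section \ref{sec:limits} with $F_\beta$ in place of $F_{N_n,\beta}$ in \eqref{eq:gn}. Indeed, given $R_n,z_n,E_n,C_n$, we can choose $N_n$ so large that $\varepsilon_n=o(\hbar)$ and the two versions of $g_n$ differ by at most $1/n$ on $|t|\le n$.

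\emph{The indicator.} The subharmonic functions $U_R(z)=R^{-3}\ln|F_\beta(Rz)|$ satisfy $U_R\le K(R^{-3}+|z|^3)$ and $U_R(0)\to0$. By compactness and Hartogs' lemma \cite[Theorem 4.1.9]{Hormander}, every sequence $R_n\to\infty$ has a subsequence along which $U_{R_n}\to U_\infty$ in $L^1_{\rm loc}$, with $U_\infty$ subharmonic and $U_\infty(0)=0$.

Let $\chi\in C^2$, and suppose that $U_\infty-\chi$ has a strict local maximum at $z$. By Hartogs' lemma and the sub-mean inequality, $U_{R_n}-\chi$ has local maxima at points $z_n\to z$, taken over a fixed neighbourhood of $z$. Put $bE_n=2\partial_z\chi(z_n)$ and $C_n=F_\beta(s_n)$. Since $R_n^3\hbar^2=1$, we have $\ln|g_n(t)|\le C|t|^2$ on each compact set for large $n$. Proposition \ref{pro:leading} and \eqref{eq:h} give
$$\nabla\chi(z)=b\nabla h(z).$$
Since $\nabla h$ is continuous, the same conclusion holds for $\chi\in C^1$ and non-strict maxima: add $|\cdot-z|^2$ to $\chi$ and approximate in $C^1$.

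Thus any $C^1$ function touching $Z=U_\infty-bh$ from above has zero gradient at the point of contact. Fix $z'\in\C$ and $r,\delta>0$. Choose a smooth radial function $\chi$ on $|z-z'|<2r$ that vanishes at $z'$, has no other critical point, is at most $\delta$ for $|z-z'|\le r$, and tends to $+\infty$ at the boundary. The maximum of $Z-\chi$ can only be at $z'$, so $Z\le Z(z')+\delta$ on $|z-z'|\le r$. Hence $Z$ is constant, and $Z(0)=0$. This proves \eqref{eq:indicator}. Hartogs' lemma also gives
\begin{equation}\label{eq:upper}
\ln|F_\beta(s)|\le bh(s)+o(|s|^3),\qquad s\to\infty .
\end{equation}

The count of zeros follows from the convergence of $\frac1{2\pi}\Delta U_R$ and the homogeneity of $h$. The constant is positive because $h$ is subharmonic, vanishes at $0$ and is not harmonic. In particular the order is exactly three. \qed

\subsection{Proofs of Theorems \ref{thm:tronquee} and \ref{thm:theta}}

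We first pass from points of contact to arbitrary points.

\begin{lem}\label{lem:everywhere}
Let $s_n\to\infty$ in a closed subsector of $\cS_+$ or $\cS_L$. Put $R_n=|s_n|$ and $E_n=\cE(z_n)$. For suitable $C_n$, a subsequence is regular, with a limit $g$ of order at most two.
\end{lem}

\begin{proof}
We may assume that $z_n\to z$. Choose $\delta>0$ so that $h$ is smooth on $|z'-z|\le2\delta$. Let $\tilde z_n$ maximize
$$U_{R_n}(z')-bh(z')-|z'-z_n|^2\qquad\text{over }|z'-z_n|\le\delta .$$
By \eqref{eq:indicator} and \eqref{eq:upper}, $\tilde z_n-z_n\to0$. Form the scaling sequence centred at $\tilde z_n$, with
$$\tilde E_n=\cE(\tilde z_n)+\tfrac2b\,\overline{(\tilde z_n-z_n)},\qquad \tilde C_n=F_\beta(R_n\tilde z_n).$$
Then $\tilde g_n(0)=1$ and $\ln|\tilde g_n(t)|\le C|t|^2$ for $|t|\le\delta/(2\hbar)$. So a subsequence is regular, with a limit $\tilde g$ of order at most two.

Proposition \ref{pro:elliptic} or \ref{pro:left} gives $\tilde E_n-\cE(\tilde z_n)=O(\hbar)$, that is, $\tilde z_n-z_n=O(\hbar)$. It follows that $\tilde E_n-E_n=O(\hbar)$ too. Hence, for suitable $C_n$, we have $g_n(t)=e^{c_nt}\tilde g_n(t+t_n)$ with $c_n$ and $t_n$ bounded. A further subsequence converges.
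\end{proof}

\emph{The left sector.} By Lemma \ref{lem:everywhere} and Proposition \ref{pro:left}, every sequence $s_n\to\infty$ in a closed subsector of $\cS_L$ has a subsequence with the limit \eqref{eq:gleft}. Hence $F_\beta$ has no large zeros in the subsector, and the value of $g'(0)/g(0)$ gives \eqref{eq:left}.

\emph{The elliptic sector.} By Lemma \ref{lem:everywhere} and Proposition \ref{pro:elliptic}, the subsequential limits in $\cS_+$ satisfy \eqref{eq:periods}. Write
$$g(t)=e^{-b\eta_At^2/(2\omega_A)}H(X),\qquad X=-bt/\omega_A .$$
In view of \eqref{eq:legendre}, the relations \eqref{eq:periods} become
$$H(X+1)=\mu_AH(X),\qquad H(X+b\tau)=\mu_B^{-1}e^{-\pi ib\tau-2\pi iX}H(X).$$
Write $\mu_A=e^{2\pi ip}$ and $\mu_B=e^{2\pi iq}$. Fourier expansion shows that $H$ is a nonzero multiple of $\theta[p,q](X\,|\,b\tau)$. Integer shifts of the real characteristics change this function only by a unimodular constant.

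Now choose $1/C(s)$ to minimize the $L^2$ norm of the error term of \eqref{eq:theta} on $|\delta|\le|s|^{-1/2}$, and put $C(s)=1$ if the minimizer is zero. Every sequence $s_n\to\infty$ in a closed subsector then has a subsequence along which the error tends to zero, locally uniformly in $t=|s_n|^{1/2}\delta$. This proves Theorem \ref{thm:theta}.

\emph{The right sector.} It remains to prove \eqref{eq:right}, which also excludes large zeros. Regard $f=1-F_\beta$ as a function of $p=\frac23s^{3/2}=p_1+ip_2$ in the half-plane $p_1\ge0$. By \eqref{eq:upper} and \eqref{eq:RRV},
\begin{equation}\label{eq:known}
\ln|f(p)|\le o(|p|^2),\qquad\ln f(p_1)=-2bp_1+o(p_1).
\end{equation}
Fix $M>0$ and $0<\delta<2b$. For $0\le\kappa\le1$ put
$$\chi_\kappa(p)=-(2b-\delta)p_1+\delta\sqrt{1+p_2^2}+(|p_2|-Mp_1)_+^2+\kappa|p|^2 .$$
For $\kappa>0$, the function $\ln|f|-\chi_\kappa$ attains its maximum. It suffices to show that these maxima stay bounded above as $\kappa\to0$. For then $\ln|f|\le\chi_0+C$, and \eqref{eq:right} follows because $M$ and $\delta$ are arbitrary.

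Suppose that the maxima tend to $+\infty$ along $\kappa_n\to0$. Let them be attained at $p^{(n)}$, corresponding to $s_n$. Then $p^{(n)}\to\infty$, and \eqref{eq:known} gives $(|p_2|-Mp_1)_+=o(|p|)$ at these points. So $s_n$ stays in a closed subsector of $\cS_R$, and the gradient $(\gamma_1,\gamma_2)$ of $\chi_{\kappa_n}$ at $p^{(n)}$ is $o(|p^{(n)}|)$. Set
$$R_n=|s_n|,\qquad bE_n=\hbar(\gamma_1-i\gamma_2)\sqrt{z_n},\qquad C_n=f(p^{(n)}).$$
Then $E_n\to0$. The gradients of the $\chi_\kappa$ are uniformly Lipschitz, so the $g_n$ are locally bounded, and a subsequence is regular.

If $(\gamma_1,\gamma_2)$ were unbounded, \eqref{eq:countright} would give $\gamma_1\to-\infty$ and $\gamma_2=o(\gamma_1)$ along a subsequence. This is impossible, since $\gamma_1\ge-2b-M|\gamma_2|$ by the form of $\chi_\kappa$. Hence $E_n=O(\hbar)$, and after passing to a subsequence we may replace $E_n$ by $0$. By Proposition \ref{pro:right},
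$$f(p^{(n)}+\cdot)/f(p^{(n)})\to G,\qquad G(0)=1,\qquad G(\cdot+\pi i/b)=G .$$
There are two cases, after a further subsequence.
\begin{itemize}
\item If $|p_2^{(n)}|\to\infty$, a step of length $\pi/b$ towards the real axis lowers $\chi_{\kappa_n}$ by at least $\delta\pi/b+o(1)$. By maximality, $|G|\le e^{-\delta\pi/b}$ at one of the points $\pm\pi i/b$. This contradicts periodicity.
\item If $p_2^{(n)}$ converges, we use that $G$ does not vanish identically on any line. So $|f(p^{(n)})|\le Cf(r_n)$ for some real $r_n=p_1^{(n)}+O(1)$. By \eqref{eq:known}, the maxima are at most $-\delta p_1^{(n)}+o(p_1^{(n)})$, which tends to $-\infty$.
\end{itemize}
Both cases are impossible, and Theorem \ref{thm:tronquee} is proved. \qed

\subsection{Proofs of the corollaries}

The zeros of $\theta[p,q](X\,|\,b\tau)$ are simple and are given by $X+q+b\tau p\in(\Z+\frac12)+b\tau(\Z+\frac12)$. By \eqref{eq:legendre}, for $\delta=O(|s|^{-1/2})$,
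$$-\frac{b\delta}{\omega_A}=b\tau\bigl(A(s+\delta)-A(s)\bigr)+B_*(s+\delta)-B_*(s)+o(1).$$
So, up to $o(|s|^{-1/2})$, the theta function in \eqref{eq:theta} vanishes where both $A(s+\delta)$ and $B_*(s+\delta)$ lie in $\Z+\frac12$. These are the points $s+\delta=s_{j,k}$, and Hurwitz's theorem gives Corollary \ref{cor:zeros}.

For Corollary \ref{cor:gap}, fix $0<\phi<\phi_0<\pi/3$. By Theorem \ref{thm:tronquee}, $\ln F_\beta(-r)$ is holomorphic and $O(|r|^3)$ for large $r$ with $|\arg r|\le\phi_0$. The remainder in \eqref{eq:duan} after the term $j=J$ obeys the same bound, and it is $O(r^{-J})$ on the positive axis.

Apply the two-constants theorem in $\{R/2<|r|<2R,\ 0<\pm\arg r<\phi_0\}$. It shows that the remainder is $O(|r|^{3-cJ})$ for $|\arg r|\le\phi$, where $c>0$ does not depend on $J$. Since $J$ is arbitrary, the expansion holds in this sector, and Cauchy's formula allows differentiation. \qed

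\end{document}
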